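\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Arbitrary geodesic flows by gluing]{Inducing arbitrary geodesic flows on infinite surfaces with unbounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a hyperbolic metric, recurrence of the geodesic flow implies its ergodicity, and both are equivalent to parabolicity of the surface. We determine what remains of this principle when the curvature is only assumed to be negative. We prove that a probability preserving flow is isomorphic to the geodesic flow of a complete $C^\infty$ surface of finite area and curvature at most $-1$ if and only if it is aperiodic and reversible. The surface can always be taken to be a parabolic Loch-Ness monster.

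In particular, Hopf's ergodicity theorem fails under an upper curvature bound alone, and the geodesic flow of such a surface can be isomorphic to an irrational linear flow on a torus. The same method gives a parabolic translation surface of finite area on which almost every direction is non-ergodic. Thus the theorem of Kerckhoff, Masur and Smillie does not extend to parabolic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A Riemann surface $X$ without a Green's function is called \emph{parabolic}, in symbols $X\in O_G$. When $X$ carries its hyperbolic metric, the Hopf--Tsuji--Sullivan theorem identifies parabolicity with the recurrence of almost every geodesic, and also with the ergodicity of the geodesic flow, see \cite{Hopf71,Sullivan}.

This theorem underlies the recent work on \emph{infinite} surfaces, those whose fundamental group is not finitely generated. Criteria for parabolicity in terms of Fenchel--Nielsen parameters were given in \cite{BHS,PS,BDS}. Motivated by a conjecture of Kahn and Markovi\'c, Hakobyan, Pandazis and \v Sari\'c \cite{HPS} showed that a careful choice of lengths and gluings near an end induces an ergodic flow, even when the cuffs are arbitrarily long. One of their main examples is the \emph{Loch-Ness monster}, the orientable surface with infinite genus and one end.

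What these constructions arrange is recurrence. Ergodicity is then supplied by Hopf's argument, and it is natural to attribute this step to negative curvature. In this paper we ask which flows can be induced by gluing near an end if the surface is only required to be complete, of finite area and negatively curved. Finite area guarantees both recurrence and parabolicity. It turns out that every flow can be induced, subject to two obvious restrictions.

\subsection{Negatively curved surfaces}

A \emph{flow} is a measurable, measure preserving action $\psi=(\psi_t)$ of $\R$ on a standard probability space. Geodesic flows always carry the normalized Liouville measure. A flow is \emph{aperiodic} if its periodic points form a null set. It is \emph{reversible} if there is a measure preserving involution $\iota$ with $\iota\psi_t=\psi_{-t}\iota$ for all $t$.

Hopf \cite{Hopf39} proved that the geodesic flow of a complete surface of finite area is ergodic if the curvature $K$ lies between two negative constants and has bounded gradient. On closed negatively curved surfaces the flow is even Bernoulli \cite{OW,Ratner}. Ergodicity was recently extended to closed surfaces with $K\le0$ and negative Euler characteristic \cite{RRW}. It also persists when the curvature blows up at a controlled rate, under the hypotheses of Burns, Masur and Wilkinson \cite{BMW}. In the other direction, Ballmann, Brin and Burns \cite{BBB} found negatively curved surfaces of finite area with irregular horocycle foliations. We are not aware of any earlier complete, negatively curved surface of finite area whose geodesic flow is known not to be ergodic.

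Our main result is a complete description of the flows that occur (see Theorem \ref{thm:precise} for a more precise form).

\begin{theorem}\label{thm:main}
A flow is isomorphic to the geodesic flow of a complete, connected $C^\infty$ surface $X$ of finite area and curvature $K\le-1$ if and only if it is aperiodic and reversible. The surface $X$ can be chosen to be a parabolic Loch-Ness monster.
\end{theorem}

The isomorphism preserves the time parameter, so no time change is involved. Particular choices of the flow give the following.

\begin{corollary}\label{cor:examples}
Each of the following occurs for the geodesic flow of some complete, connected $C^\infty$ surface of finite area with $K\le-1$.
\begin{enumerate}
\item The flow is not ergodic, and every ergodic component has measure zero.
\item The flow is isomorphic to an irrational linear flow on the $2$-torus. Hence it is ergodic but not weakly mixing, and its entropy is zero, although unstable Jacobi fields grow at least like $e^t$.
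\item On an invariant set of measure $1/2$, the flow is isomorphic to an arbitrary prescribed aperiodic flow.
\end{enumerate}
\end{corollary}

Since these surfaces are parabolic, the hyperbolic metric in the same conformal class has an ergodic geodesic flow.

The closest realization theorem known to us is due to Arnoux, Ornstein and Weiss \cite{AOW}, who represent every ergodic flow as a smooth flow on an open surface. See also Riquelme's examples \cite{Riquelme}, which violate Ruelle's inequality on non-compact manifolds. The additional difficulty for geodesic flows is that a change of the metric near a point affects all directions through that point at once.

\subsection{Flat surfaces}

Parabolicity also has a description by flat geodesics. By Marden and Strebel \cite{MS} and \v Sari\'c \cite{Saric}, $X\in O_G$ if and only if almost every horizontal trajectory of every integrable holomorphic quadratic differential on $X$ is recurrent. On a closed surface much more is true: almost every direction is uniquely ergodic, by Kerckhoff, Masur and Smillie \cite{KMS}. For infinite translation surfaces, Trevi\~no \cite{Trevino} gave a criterion for ergodicity in finite area, and Fr\k{a}czek and Ulcigrai \cite{FU} found examples of infinite area on which almost no direction is ergodic. We show that finite area and parabolicity together do not suffice.

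\begin{theorem}\label{thm:flat}
There is a parabolic Loch-Ness monster Riemann surface with a square integrable holomorphic $1$-form whose straight line flow is non-ergodic in almost every direction. It is a double cover of a once-punctured flat torus, branched over a sequence of points that converges to the puncture.
\end{theorem}

\subsection{Overview and open questions}

Table \ref{table} compares our results with the earlier ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|p{3.2cm}|p{2.3cm}|p{3.6cm}|p{1.7cm}|}
\hline
\textbf{Metric}&\textbf{Surface}&\textbf{Flow}&\textbf{Reference}\\ \hline
$K=-1$&$X\in O_G$&ergodic&\cite{Hopf71,Sullivan}\\ \hline
$-b\le K\le-1$, $|\nabla K|\le b$&finite area&ergodic&\cite{Hopf39}\\ \hline
$K\le-1$&finite area&any aperiodic reversible flow&Thm.~\ref{thm:main}\\ \hline
translation&closed&ergodic in a.e.\ direction&\cite{KMS}\\ \hline
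translation&finite area, $X\in O_G$&can be non-ergodic in a.e.\ direction&Thm.~\ref{thm:flat}\\ \hline
\end{tabular}
\vskip .2cm
\caption{Recurrence and ergodicity.}\label{table}
\end{table}

We start from a hyperbolic surface with a cusp and add handles by gluing pairs of slits crosswise. The cone points so created have angle $4\pi$, and they can be smoothed in negative curvature. In \S\ref{sec:shadow} we arrange many small slits so that they act only on a prescribed set of geodesics. This is a finite, mod $2$ version of the Venetian blind construction, which goes back to Besicovitch and underlies the theorems of Davies \cite{Davies} and Falconer \cite{Falconer} on prescribed projections. In \S\ref{sec:handles} we deduce that handles can imitate any reversible way of cutting and reconnecting geodesics inside an annulus.

The imitation is only approximate, and the handles cannot be removed later. In \S\ref{sec:reduction} we show that a small error can be repaired \emph{exactly} by reconnecting geodesics in one annulus farther down the cusp. The two steps are alternated in \S\ref{sec:proof}, with successive conjugacies in the manner of Anosov and Katok \cite{AK}. Theorem \ref{thm:flat} is proved in \S\ref{sec:flat}.

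Our surfaces have infinite genus, and their curvature is unbounded below. The method gives no information on the following questions.

\begin{problem}
Let $X$ be complete, of finite area, with $K\le-1$. Is the geodesic flow ergodic if $X$ has finite topological type? What if $X$ is a flute surface?
\end{problem}

\begin{problem}
Find conditions on the Fenchel--Nielsen parameters of $X\in O_G$ under which every integrable holomorphic quadratic differential on $X$ is ergodic in almost every direction.
\end{problem}

\section{Preliminaries}\label{sec:prelim}

Fix an oriented hyperbolic surface $N$ of finite area with one cusp, and a number $0<\kappa\le1/2$. Let $y\ge0$ be the depth in the cusp, measured from an embedded horocycle. For $n\ge1$ we use the annuli
$$
U_n=\{4n<y<4n+1\},\qquad U_n^+=\{4n-1<y<4n+2\}.
$$
Put $Z=T^1N$. Let $\mu$ be the normalized Liouville measure, let $\iota v=-v$, and let $d$ be the minimum of $1$ and the Sasaki distance. The numbers $w_n=\mu(T^1U_n)$ are summable. All sets and maps are Borel, and null sets are ignored.

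\subsection{Reversible flows}

Let $\G$ be the group of automorphisms of $(Z,\mu)$ commuting with $\iota$, with the topology of convergence in measure. Let $\F$ be the set of flows on $(Z,\mu)$ reversed by $\iota$, with the metric
$$
D(\varphi,\psi)=\int_0^\infty e^{-t}\int_Z d(\varphi_tz,\psi_tz)\,d\mu(z)\,dt .
$$
We often use the following consequence of Lusin's theorem.
\begin{itemize}
\item[(L)] If measure preserving maps $k_m$ converge in measure on some set to a measure preserving map $k$, then $f\circ k_m\to f\circ k$ in measure on that set, for every Borel map $f$ into a separable metric space.
\end{itemize}
In particular, convergence in $\G$ and in $\F$ depends only on the measure space and not on $d$. The group $\G$ is a topological group, and $k^{-1}\psi k$ depends continuously on $k$. A sequence $h_n$ converges in $\G$ if $h_nE$ and $h_n^{-1}E$ are Cauchy in the measure algebra for a dense collection of sets $E$.

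Orbits are always taken in a model in which the flow and its reversing involution generate an everywhere defined Borel action \cite{Mackey}. For a geodesic flow this model is the unit tangent bundle.

\begin{lemma}\label{lem:free}
Almost every orbit of an aperiodic reversible flow is different from its reverse. Every such flow is isomorphic to an element of $\F$.
\end{lemma}

\begin{proof}
If the involution preserves a non-periodic orbit, it acts on it as a reflection, with exactly one fixed point. The images of these fixed points at times in $[0,1)$ form a wandering set, which must be null. This proves the first claim. The involution therefore acts freely on a non-atomic probability space, and any two such involutions are isomorphic.
\end{proof}

\subsection{Sections and towers}

Let $\varphi\in\F$ be aperiodic. A \emph{section} is a set $C$ on which the \emph{flux}
$$
\nu(B)=\int_Z\#\{t\in[0,1):\varphi_tz\in B\}\,d\mu(z),\qquad B\subset C,
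$$
is a finite measure. Almost every orbit meets $C$ in a discrete set of times, and the differences between consecutive times are the \emph{gaps} of $C$. We recall some standard facts from the theory of special flows \cite{AmK}. The measure $\nu$ has no atoms. It is preserved by the first return map, and more generally by injective maps that move points along their orbits. In the coordinates $(v,t)\mapsto\varphi_tv$ we have $d\mu=d\nu\,dt$.

A \emph{family} consists of a section $B$ and a function $\lambda:B\to(0,\infty)$ such that the segments $\varphi_{(0,\lambda(b))}b$ and their reverses are all disjoint. We treat a segment and its reverse as one object. The \emph{flux} of the family is $\nu(B)$. Its \emph{mass} is the measure $2\int\lambda\,d\nu$ of the set it covers. A \emph{tower} of height $T$ is a family with $\lambda\equiv T$, and its segments are called \emph{columns}.

Consider two families, possibly for different flows. A bijection of their bases that preserves flux and length extends to a measure preserving bijection between the sets they cover. The extension commutes with $\iota$ and intertwines the flows along the segments. We call it a \emph{matching}. Note that any two sections of equal flux admit a flux preserving bijection.

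We need Rokhlin's lemma in the following form.

\begin{lemma}\label{lem:tower}
Let $\varphi\in\F$ be aperiodic and $T,\eta>0$. There is a tower of height $T$ and mass greater than $1-\eta$. There is also a tower of height $T$ and mass less than $\eta$ which meets almost every orbit.
\end{lemma}

\begin{proof}
Take a section $C_0$ with gaps bounded below that meets almost every orbit \cite{AmK,Wagh}. Let $H>\max(T,T/\eta)$. Join distinct $v,v'\in C_0$ if $v'=\varphi_tv$ or $v'=\iota\varphi_tv$ for some $|t|\le H$. This graph has bounded degree, so it has a Borel maximal independent set $Y$ \cite{KST}. The section $Y\cup\iota Y$ meets almost every orbit, and by Lemma \ref{lem:free} its gaps are at least $H$. By recurrence it cuts $Z$ into a family of segments of length at least $H$. For the first tower, cut as many columns as possible from each segment. For the second, cut only one.
\end{proof}

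\subsection{Adding handles}\label{sec:surgery}

Let $s$ be a short geodesic segment in a region of curvature $-1$. Let $g$ be an orientation preserving isometry defined near $s$, with $gs$ disjoint from $s$. Cut along $s$ and $gs$, and use $g$ to glue each side of $s$ to the opposite side of $gs$. This adds a handle. The new metric is hyperbolic except at two cone points of angle $4\pi$. A geodesic that reaches $s$ with velocity $v$ continues from $gv$, and one that reaches $gs$ with velocity $gv$ continues from $v$.

Near a cone point the metric is $dr^2+4\sinh^2r\,d\theta^2$, with $\theta\in\R/2\pi\Z$. In the coordinate $x=2(\cosh r-1)$ it becomes
\begin{equation}\label{eq:metric}
\frac{dx^2}{F(x)}+F(x)\,d\theta^2,\qquad F(x)=x^2+4x .
\end{equation}
For any smooth $F$ that is positive for $x>0$, the metric \eqref{eq:metric} has area form $dx\,d\theta$ and curvature $-F''/2$. It is smooth at the origin if $F(0)=0$ and $F'(0)=2$. Let $\chi\ge0$ be a cutoff function with small support, equal to $1$ near $0$. We replace $F$ by
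$$
x^2+4x-\delta\bigl(1-e^{-2x/\delta}\bigr)\chi(x).
$$
This function has derivative $2$ at $0$, and its second derivative is at least $2-o(1)$ as $\delta\to0$. Hence a cone point can be smoothed inside an arbitrarily small disk, with $K\le-1+\kappa$ and with no change of the area form.

A smooth surface $M$ obtained from $N$ by adding finitely many handles and smoothing in this way is called \emph{admissible}. We identify $T^1M$ with $Z$ up to a null set. Off the slits and the smoothing disks the identification is the identity. In the disks it preserves $x$, $\theta$ and the angle with $\partial_x$. It respects $\mu$ and $\iota$, so the geodesic flow of $M$ becomes an element of $\F$. This flow is aperiodic. It is ergodic by Hopf's theorem \cite{Hopf39}, because $M$ has finite area and is hyperbolic outside a compact set.

\subsection{Rewirings}

Let $\varphi$ be the geodesic flow of an admissible surface.

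\begin{definition}
Let $C$ be an $\iota$-invariant section, and let $J:C\to C$ be a flux preserving bijection with $\iota J\iota=J^{-1}$. The \emph{rewiring} $\varphi^J$ is the flow that follows $\varphi$ until it reaches a point $v\in C$ and then continues from $Jv$. It is a rewiring \emph{over} a set $V$ if all vectors of $C$ are based in $V$.
\end{definition}

Let $R$ be the first return map to $C$ and $r$ the return time. Then $\varphi^J$ is the special flow over $JR$ with roof $r$, and it belongs to $\F$. Fixed points of $J$ can be removed from $C$ without changing the flow.

Suppose that the gaps of $C$ are bounded below, and let $a:C\to\R$ be a uniformly small function with $a(\iota v)=-a(v)$. To \emph{slide} the rewiring by $a$ means to replace each $v\in C$ by $\varphi_{a(v)}v$ and to transport $J$ to the new section.

\begin{lemma}\label{lem:continuity}
If $J_m\to J$ in measure on $C$, then $\varphi^{J_m}\to\varphi^J$. If the gaps of $C$ are bounded below, this remains true when $\varphi^{J_m}$ is slid by $a_m$ with $\sup|a_m|\to0$.
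\end{lemma}

\begin{proof}
Let the orbit of $z$ first reach $C$ at time $r_0$ and at the point $v$. The distribution of $v$ is absolutely continuous with respect to $\nu$. Put $v_1=Jv$ and $v_{i+1}=JRv_i$, and fix $t>0$. For almost every $z$ with $r_0<t$ there is $j$ such that
$$
\varphi^J_tz=\varphi_sv_j,\qquad s=t-r_0-\sum_{i<j}r(v_i)\in(0,r(v_j)).
$$
By (L), applied to $\nu$, the points $v_i$ and the numbers $r(v_i)$ formed with $J_m$ converge in measure to those formed with $J$. Sliding changes $s$ by at most $2j\sup|a_m|$. The lemma follows because $\varphi$ is continuous on the unit tangent bundle.
\end{proof}

\section{Slits with a prescribed shadow}\label{sec:shadow}

In this section we work in the hyperbolic or the Euclidean plane, with the invariant measure on the space of complete geodesics.

\begin{theorem}\label{thm:shadow}
Let $I$ be a compact geodesic segment, $V$ a neighborhood of $I$, $\Lambda$ a set of geodesics crossing $I$, and $\eps>0$. There is a finite collection $S$ of disjoint geodesic segments in $V$ with the following property. Outside an exceptional set of geodesics of measure less than $\eps$, every geodesic in $\Lambda$ crosses an odd number of segments of $S$, and every other geodesic crosses none.
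\end{theorem}

\begin{proof}
We may assume that $V$ is bounded. In the Klein model geodesics are straight, and on the lines meeting $V$ the two invariant measures are comparable. So it is enough to treat the Euclidean case. Disjointness can be arranged at the end, by putting the segments in general position and deleting tiny intervals around their intersection points. This affects a set of lines of arbitrarily small measure.

Put $I$ on the vertical axis, and represent the line $y=ax+b$ by the point $(a,b)$. For large $a^*$, the lines with $|a|>a^*$ that meet $V$ have small measure, and we declare them exceptional. From now on we use Lebesgue measure on the strip $|a|\le a^*$. Identify the point $(x,y)$ with the affine function $p(a)=y-ax$. The line $(a,b)$ crosses the segment $[p,p']$ exactly when $b$ lies between $p(a)$ and $p'(a)$. The \emph{shadow} of a collection of segments is the set of lines crossing at least one of them. Its \emph{odd set} is the set of lines crossing an odd number of them.

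\smallskip
\noindent\emph{Claim.} Let $Q=[a_0-\delta,a_0+\delta]\times[b_0,b_1]$ be a rectangle in the strip, with $\{0\}\times[b_0,b_1]\subset I$. There is a finite collection of segments in $V$ whose odd set covers at least $1/6$ of $Q$, and whose shadow has arbitrarily small measure outside $Q$.
\smallskip

Say that $[p,p']$ has \emph{size} $c>0$ and \emph{type} $\lambda$ if
$$
p'(a)-p(a)=c\,\bigl(1+\lambda(a-a_0)\bigr).
$$
Given such a segment, an integer $q$ and a number $\lambda'$, divide the segment into $q$ equal parts. Replace each part by the segment of size $c/q$ and type $\lambda'$ with the same initial point. The total size is unchanged, and the new segments lie within $O(1/q)$ of the old one. For each fixed $a$, the odd set changes by a set of length at most $c\,|\lambda-\lambda'|\,|a-a_0|$.

Generation $0$ is the segment $\{0\}\times[b_0,b_1]$, which has size $\beta=b_1-b_0$ and type $\lambda_0=0$. Fix $\eta>0$. Let $\lambda_0,\dots,\lambda_m$ increase from $0$ to $1/\delta$ and then decrease to $-1/\delta$, in steps of at most $\eta$. Generation $j$ is obtained by applying the above operation, with $\lambda'=\lambda_j$, to every segment of generation $j-1$. We show that generation $m$ satisfies the claim.

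The total variation of $(\lambda_j)$ is $3/\delta$. So for each $a$ the final odd set covers $[b_0,b_1]$ except for length $3\beta|a-a_0|/\delta$. Integrating over $|a-a_0|\le\delta/3$, we see that it covers a part of $Q$ of measure at least $\beta\delta/3=|Q|/6$.

Choose the integers $q$ to grow rapidly from one generation to the next. Then generation $m$ lies in $V$, and it lies so close to each earlier generation that its shadow is contained in the shadow of that generation up to measure $\eta/(m+1)$. For $|a-a_0|\le\delta$, the shadow of generation $0$ lies in $Q$. For $|a-a_0|>\delta$, some $\lambda_j$ is within $\eta$ of $-1/(a-a_0)$, and the shadow of generation $j$ at $a$ has length at most
$$
\beta\,|1+\lambda_j(a-a_0)|\le2a^*\beta\eta .
$$
Thus the final shadow has measure at most $\eta+4(a^*)^2\beta\eta$ outside $Q$. This proves the claim.

Now start with the empty collection. Suppose that the part of $\Lambda$ outside the current odd set has measure $u$. Approximate this part by finitely many disjoint rectangles, and add the segments that the claim gives for each rectangle. Up to an error that we may take as small as we like, $u$ drops to at most $5u/6$ and the shadow outside $\Lambda$ does not grow. Finitely many repetitions finish the proof.
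\end{proof}

\section{Approximating rewirings by adding handles}\label{sec:handles}

In this section $\varphi$ is the geodesic flow of an admissible surface $M$ that coincides with $N$ on $U_n^+$. We prove

\begin{theorem}\label{thm:handles}
Every aperiodic rewiring $\varphi^J$ over $\overline{U}_n$ is a limit in $\F$ of geodesic flows of admissible surfaces that differ from $M$ only inside $U_n^+$ and have larger genus.
\end{theorem}

\begin{proof}
We replace $\varphi^J$ several times by an arbitrarily close flow of a more special kind. After each replacement we keep the notation $(C,J)$.

\smallskip
\emph{Step 1: finite cycles.} The map $\sigma=\iota J$ is an involution of $C$. If $\sigma v=v$, then the $\varphi^J$-orbit arriving at $v$ is its own reverse. So the fixed points of $\sigma$ have zero flux, by Lemma \ref{lem:free}. Consider the graph on $C$ whose edges join $v$ to $\iota v$ and to $\sigma v$.

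For small $\tau>0$, remove the vertices that lie within time $\tau$ of another point of $C$. They form an $\iota$-invariant set whose flux tends to $0$ with $\tau$, and we redefine $J$ to be the identity on it. In the infinite components of the remaining graph, choose a Borel maximal $q$-separated set of vertices \cite{KST} and delete the $\sigma$-edges at these vertices. This affects flux $O(1/q)$.

Every component is now a finite alternating cycle, or a finite alternating path that begins and ends with an $\iota$-edge. Close each path by a new $\sigma$-edge. The new $\sigma$ preserves flux, since it is piecewise a word in $\iota$ and the old $\sigma$. By Lemma \ref{lem:continuity}, the new map $J=\iota\sigma$ gives a flow close to the old one.

The cycles have even length, so we can write $C=C^+\sqcup\iota C^+$ with both $\iota$ and $\sigma$ exchanging the two parts. Then $J$ preserves $C^+$ and has finite orbits. The gaps of $C$ are at least $\tau$.

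\smallskip
\emph{Step 2: exchanges in pairs.} A cyclic permutation is a product of two involutions. Hence $J=J_2J_1$ on $C^+$, where $J_1$ and $J_2$ are flux preserving involutions of $C^+$. For $0<\eps<\tau/3$, consider the section formed by $C^+$, $\varphi_\eps C^+$ and their reverses. Use $J_1$ on $C^+$ and $\varphi_\eps J_2\varphi_{-\eps}$ on $\varphi_\eps C^+$, and extend the map so that it commutes with $\iota$.

An orbit that arrives at $v\in C^+$ is at $\varphi_\eps Jv$ after time $\eps$, exactly as before. So the new flow is conjugate to the old one by an element of $\G$ supported on a set of measure $O(\eps)$. After removing fixed points we may therefore assume that $J$ is an involution commuting with $\iota$, and that
$$
C=A\sqcup JA\sqcup\iota A\sqcup\iota JA .
$$
The gaps of $C$ are still bounded below, and $C$ lies in a compact subset of $T^1U_n^+$.

\smallskip
\emph{Step 3: exchanges by isometries.} Take a new $\eps$, much smaller than the gaps and the injectivity radius. Partition $A$ into finitely many sets $B$ such that $B$ and $JB$ have diameter less than $\eps$. Lift $B$ and $JB$ to the hyperbolic plane. Each of them is in bijection with the set of oriented geodesics tangent to it, and flux corresponds to a fixed multiple of the invariant measure. We obtain two sets $\Lambda$, $\Lambda'$ of geodesics with equal measure.

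Choose $v\in B$ and $v'\in JB$ whose geodesics are density points of $\Lambda$ and $\Lambda'$. The orientation preserving isometry $g$ with $gv=v'$ maps a subset of $\Lambda$ of positive measure into $\Lambda'$. Remove this subset and its image, and repeat. By exhaustion we obtain a measure preserving bijection $\Lambda\to\Lambda'$ that is given by such isometries on countably many pieces. Redefine $J$ on $B$ by this bijection, and extend it as an involution commuting with $\iota$. The set $JB$ is unchanged, so $J$ moves by at most $\eps$.

Slide $B$ so that its vectors are based on a short segment perpendicular to one of them. Then slide $JB$ so that $Jv=gv$ on the piece belonging to $g$. Both slides have size $O(\eps)$. Finally, keep only compact subsets of finitely many pieces, at the cost of an arbitrarily small flux. By Lemma \ref{lem:continuity} we may now assume that $J$ is given by finitely many triples $(I_j,A_j,g_j)$ with these properties:
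\begin{itemize}
\item $I_j$ is a short geodesic segment, and $g_j$ is an orientation preserving isometry from a disk around $I_j$ onto another disk, both embedded in $U_n^+$;
\item $A_j$ is a compact set of unit vectors based on $I_j$ and transverse to it;
\item $C$ is the disjoint union of the sets $A_j$, $\iota A_j$, $g_jA_j$, $\iota g_jA_j$, and the involution $J$ equals $g_j$ on $A_j\cup\iota A_j$.
\end{itemize}
Let $\tau>0$ again denote a lower bound for the gaps.

\smallskip
\emph{Step 4: slits.} Let $\Lambda_j$ be the set of geodesics tangent to $A_j$, and let $0<\rho<\tau/4$. By transversality, $I_j$ has a neighborhood $V_j$ so thin that the geodesic of $\Lambda_j$ through $v\in A_j$ meets $V_j$ only within time $\rho$ of $v$. Theorem \ref{thm:shadow}, with a new $\eps$, gives a collection $S_j$ in $V_j$. As in its proof, we can make all segments of all the collections $S_j$ and $g_jS_j$ disjoint. To do so, put them in general position, and delete from $S_j$ tiny intervals around the points that are intersection points or are mapped to intersection points by $g_j$.

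Glue every $s\in S_j$ crosswise to $g_js$. Let $\varphi'$ be the geodesic flow of the resulting cone surface. It is defined almost everywhere.

Call a vector \emph{exceptional} if it is based in some $V_j$ and tangent to an exceptional geodesic for $S_j$, or if it is the image of such a vector under $g_j$. A non-exceptional vector that crosses a slit of $S_j$ lies within time $\rho$ of $A_j\cup\iota A_j$. The corresponding statement holds for $g_jS_j$. In particular, non-exceptional arcs of $\varphi$-orbits cross no slits farther than time $\rho$ from $C$.

Now let $v\in A_j\cup\iota A_j$, and suppose that the arc $\gamma=\varphi_{[-\rho,\rho]}v$ and its image $g_j\gamma$ contain no exceptional vector. Since the gaps exceed $2\rho$, the arc $\gamma$ crosses only slits of $S_j$, and it crosses an odd number of them. The arc $g_j\gamma$ crosses only the corresponding slits of $g_jS_j$, at the same times. A $\varphi'$-orbit entering one of the two arcs therefore switches between them an odd number of times. It leaves along the other arc, exactly as the $\varphi^J$-orbit does.

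Fix $t>0$. We have shown that $\varphi'_tz=\varphi^J_tz$, except in two cases. The first is that $z$ or $\varphi^J_tz$ lies within time $\rho$ of $C$, which happens on a set of measure $O(\rho)$. The second is that a geodesic piece of $\varphi^J_{[0,t]}z$, prolonged by $\rho$ at both ends, contains an exceptional vector.

The set $E$ of vectors within $\varphi$-time $\tau$ of an exceptional vector has measure $O(\eps)$. In the second case the $\varphi^J$-orbit of $z$ spends time at least $\tau/2$ in $E$ during $[-\tau,t+\tau]$. By invariance of $\mu$, this happens on a set of measure at most $2(t+2\tau)\mu(E)/\tau$. Hence $\varphi'\to\varphi^J$ as $\rho,\eps\to0$. If no slit was used, we add one very short pair.

\smallskip
\emph{Step 5: smoothing.} Smooth the cone points as in \S\ref{sec:surgery}. Almost every $\varphi'$-orbit segment avoids the cone points, and so it avoids the smoothing disks once they are small enough. Thus the geodesic flows of the smooth surfaces converge to $\varphi'$ as the disks shrink.
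\end{proof}

\section{A reduction from arbitrary flows to rewirings}\label{sec:reduction}

We say that a flow \emph{visits} $U_n$ if almost every orbit lies in $T^1U_n$ for a set of times of positive measure. The next theorem repairs the error left by Theorem \ref{thm:handles}. It is essential that $\delta$ does not depend on $\varphi$.

\begin{theorem}\label{thm:reduction}
Let $\psi\in\F$ be aperiodic and $n\ge1$. Let $\varphi$ be the geodesic flow of an admissible surface that coincides with $N$ on $\{y>4n-1\}$.
\begin{enumerate}
\item There is $k\in\G$ such that $k^{-1}\psi k$ is a rewiring of $\varphi$ over $\overline U_n$ and visits $U_{n+1}$.
\item Suppose that $\psi$ visits $U_n$, and let $\mathcal E$ be a finite collection of subsets of $Z$. There is $\delta=\delta(\psi,n,\mathcal E)>0$ such that, if $D(\varphi,\psi)<\delta$, then $k$ can be chosen with $\mu(kE\triangle E)\le2w_n$ for all $E\in\mathcal E$.
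\end{enumerate}
\end{theorem}

Write $W=T^1U_n$ and $w=w_n$. The vectors based on $\partial U_n$ form a section. Since $\varphi$ is ergodic, this section cuts almost every $\varphi$-orbit into finite \emph{inner} segments, which lie in $W$, and finite \emph{outer} segments. We may cut inner segments freely, but outer segments must be kept whole.

A \emph{placement} is a matching of a subfamily of the outer segments with a family of $\psi$-segments. Its \emph{deficit} is the mass of the outer segments that are not placed.

\begin{lemma}\label{lem:complete}
A placement with deficit $u$ can be changed into a placement with deficit zero. The previously placed segments stay on their $\psi$-orbits, and those that are moved have total mass at most $8u/w$.
\end{lemma}

\begin{proof}
Let $u'=\min(u/2,w^2/16)$. We first place an additional mass $u'$ while moving a mass of at most $8u'/w$. Choose unplaced segments of total mass $u'$ whose lengths are bounded, say by $L$. Take a $\psi$-tower of height $H=4L/w$ and mass greater than $1-w/4$.

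The \emph{free set}, which is not covered by placed segments, has measure at least $w$. At most $w/4$ of it lies outside the tower, and at most $w/4$ lies in columns whose free length is less than $L$. So the columns with free length at least $L$ have mass at least $w/2$. Such a column contains finitely many placed segments. Push those that lie entirely inside it toward the bottom, and leave in place those that protrude from its ends. This opens a free interval of length at least $L$.

Consider the chosen segments with lengths in $(2^{-j-1}L,2^{-j}L]$, and let $\nu_j$ be their flux. Take columns as above of flux $2^{-j}\nu_j$. Cut $2^j$ slots of length $2^{-j}L$ from the free interval of each, and assign the segments to the slots by a flux preserving bijection. The mass of these columns is at most $2H/L=8/w$ times the mass of the segments. Summed over $j\ge0$, we need columns of mass at most $8u'/w\le w/2$, and this much is available. We push segments only in the columns that are used.

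Repeat this step indefinitely. The deficits tend to $0$, and the masses moved have sum at most $8u/w$. By the Borel--Cantelli lemma almost every segment is moved only finitely often. The final positions form the required placement.
\end{proof}

\begin{lemma}\label{lem:start}
Suppose that $\psi$ visits $U_n$, and let $\eta>0$. There is $\delta=\delta(\psi,n,\eta)>0$ with the following property. If $D(\varphi,\psi)<\delta$, then there is a placement $k_0$ of segments of bounded length, with deficit at most $8\eta$, such that the integral of $d(k_0z,z)$ over its domain is at most $\eta$.
\end{lemma}

\begin{proof}
Put $f_\psi(z)=\int_0^L1_W(\psi_tz)\,dt$. By recurrence we can choose $L$ so that $\mu\{f_\psi=0\}<\eta$. As $\varphi\to\psi$ we have $f_\varphi\to f_\psi$ in $L^1$. So for small $\delta$,
\begin{equation}\label{eq:short}
\mu\{f_\varphi=0\}<\eta .
\end{equation}

Let $T=L/\eta$. Let $\mathcal X$ be the separable metric space of measurable paths $p:[0,T]\to Z$, with the distance $\frac1T\int_0^Td(p(t),p'(t))\,dt$. The reversal $p^*(t)=\iota p(T-t)$ is an isometry of $\mathcal X$. Let $P_\psi$ be the distribution of the path $t\mapsto\psi_tz$. Choose finitely many disjoint \emph{cells} $Q\subset\mathcal X$, permuted by the reversal, of total $P_\psi$-measure greater than $1-\eta$. We require that each cell has diameter less than $\eta$ and $P_\psi$-null boundary. As $\varphi\to\psi$ the paths converge in probability, so for small $\delta$ we have $\sum_Q|P_\varphi(Q)-P_\psi(Q)|<\eta$.

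Given a $\varphi$-tower of height $T$, let $m_\varphi(Q)$ be the measure covered by the oriented columns whose paths lie in $Q$. We claim that the tower can be chosen with
\begin{equation}\label{eq:names}
\sum_Q|m_\varphi(Q)-P_\varphi(Q)|<\eta .
\end{equation}
Start with a tower of height $(q+1)T$ and mass close to $1$, where $q$ is large. For $s\in[0,T)$, cut its columns at the heights $s,s+T,\dots,s+qT$ to obtain a tower of height $T$. Weight the initial points of the oriented columns by $T$ times the flux. Averaged over $s$, their distribution is the restriction of $\mu$ to a set of measure close to $1$. So \eqref{eq:names} holds for the averages of the numbers $m_\varphi(Q)$. Now split the base of the tall tower into many parts of equal flux, and choose $s$ independently and uniformly on each part. The law of large numbers gives a choice for which \eqref{eq:names} holds. Choose a $\psi$-tower in the same way.

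For each pair $\{Q,Q^*\}$, match as much flux as possible of the $\varphi$-columns with paths in $Q$ to $\psi$-columns with paths in $Q$. This gives a matching $k_0$ on a set of measure at least $1-4\eta$. Matched paths lie in the same cell, so $\int d(k_0z,z)\,d\mu\le\eta$.

Restrict $k_0$ to the outer segments that lie entirely in a matched column. Suppose that $z\notin W$ lies in a matched column at a height in $(L,T-L)$, and that $f_\varphi(z)>0$ and $f_\varphi(\iota z)>0$. Then the outer segment through $z$ lies in that column. By \eqref{eq:short}, the deficit is at most $4\eta+2L/T+2\eta=8\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Fix a small $\eta>0$. For (1), start with the empty placement. For (2), start with the placement $k_0$ of Lemma \ref{lem:start}.

We first prepare the visits to $U_{n+1}$. Choose $L'$ so that the outer segments of length at most $L'$ that pass through $U_{n+1}$ have positive flux. By Lemma \ref{lem:tower} there is a $\psi$-tower of height $L'$ and arbitrarily small mass that meets almost every orbit. Withdraw the placed segments that meet this tower. Then put one of the above outer segments into each column, withdrawing it from its old position if it had one. The placed segments have bounded length, so all this can be done by changing the placement on mass less than $\eta$.

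Now apply Lemma \ref{lem:complete}. We obtain a placement $k$ of all outer segments, such that almost every $\psi$-orbit contains the image of a segment passing through $U_{n+1}$.

Next we extend $k$ to $W$. The inner segments form a family of mass $w$, and so do the $\psi$-intervals between the placed segments. Take the one of these two families with the smaller flux, and pair its segments with segments of the other by a flux preserving injection. In each pair, match and remove initial pieces whose length is the smaller of the two lengths. Repeat with what is left.

Let $\nu_m$ be the flux paired in round $m$. In that round the combined flux of the two families drops by at least $\nu_m$, so $\sum\nu_m<\infty$. At the start of round $m$, one of the two families consists of parts of original segments of flux $\nu_m$. Since $\nu_m\to0$ and the two remaining masses are equal, these masses tend to $0$.

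We have now defined $k\in\G$ as a matching between two families of full mass and finite flux. The endpoints of the $\varphi$-segments form an $\iota$-invariant section $C$ based in $\overline U_n$. The flow $k^{-1}\psi k$ runs through the same segments as $\varphi$, in a different order. Let $J$ send the terminal point of each segment to the initial point of the segment that follows it in the new order. Then $J$ preserves flux, because the first return maps of both flows do. Reversibility gives $\iota J\iota=J^{-1}$. Thus $k^{-1}\psi k=\varphi^J$, and this flow visits $U_{n+1}$. This proves (1).

In case (2), $k$ agrees with $k_0$ on $Z\setminus W$ outside a set of measure $O(\eta/w)$. Hence
$$
\int_{Z\setminus W}d(kz,z)\,d\mu=O(\eta/w),
$$
with an absolute implied constant. By (L), if $\eta$ is small in terms of $n$ and $\mathcal E$, then $\int_{Z\setminus W}|1_E\circ k-1_E|\,d\mu\le w$ for all $E\in\mathcal E$. Therefore $\mu(kE\triangle E)=\mu(E\triangle k^{-1}E)\le2w$.
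\end{proof}

\section{Loch-Ness monster surfaces with prescribed geodesic flows}\label{sec:proof}

We now alternate Theorems \ref{thm:reduction} and \ref{thm:handles} along the cusp.

\begin{theorem}\label{thm:precise}
Let $\psi$ be an aperiodic reversible flow. Let $N$ be an oriented hyperbolic surface of finite area with one cusp, let $N_0\subset N$ be compact, and let $0<\kappa\le1/2$. There is a complete $C^\infty$ Loch-Ness monster surface $X\in O_G$ such that
\begin{enumerate}
\item $X$ has the same area as $N$ and contains an isometric copy of $N_0$;
\item $K\le-1+\kappa$ everywhere, and $K=-1$ outside a set of area less than $\kappa$;
\item the geodesic flow of $X$ is isomorphic to $\psi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose the horocycle $\{y=0\}$ beyond $N_0$. By Lemma \ref{lem:free} we may assume that $\psi\in\F$. Let $E_1,E_2,\dots$ be dense in the measure algebra of $Z$. We construct admissible surfaces $M_n$, with geodesic flows $\varphi^{(n)}$, and elements $h_n\in\G$. We start from $M_0=N$ and $h_0=\mathrm{id}$, and we write
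$$
\psi^{(n)}=h_n^{-1}\psi h_n,\qquad \mathcal E_n=\{E_i,\ h_n^{-1}E_i:\ i\le n\}.
$$
For $n\ge1$ we require that $M_n$ differs from $M_{n-1}$ only inside $U_n^+$, that $\psi^{(n)}$ visits $U_{n+1}$, and that
\begin{equation}\label{eq:induction}
D(\varphi^{(n)},\psi^{(n)})<\min\bigl\{1/n,\ \delta(\psi^{(n)},n+1,\mathcal E_n)\bigr\}.
\end{equation}

Suppose that $M_{n-1}$ and $h_{n-1}$ are given. Theorem \ref{thm:reduction}, applied to $\psi^{(n-1)}$ and $\varphi^{(n-1)}$, gives $k_n\in\G$. Put $h_n=h_{n-1}k_n$. Then $\psi^{(n)}$ is a rewiring of $\varphi^{(n-1)}$ over $\overline U_n$, and it visits $U_{n+1}$. If $n\ge2$, then \eqref{eq:induction} for $n-1$ allows us to require also that
\begin{equation}\label{eq:cauchy}
\mu(k_nE\triangle E)\le2w_n\qquad\text{for all }E\in\mathcal E_{n-1}.
\end{equation}
The right side of \eqref{eq:induction} is now determined. Theorem \ref{thm:handles} gives a surface $M_n$ that satisfies \eqref{eq:induction}. We take its new smoothing disks to have total area less than $2^{-n}\kappa$. This completes the induction.

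The annuli $U_n^+$ are disjoint and leave every compact set. So we can perform all the modifications at once and obtain a smooth, connected, oriented surface $X$ that satisfies (1) and (2). It has infinite genus and one end. The bands $\{4n+2\le y\le4n+3\}$ are unchanged, and each of them separates a compact subsurface from the end. They have width $1$, so $X$ is complete. Their moduli tend to infinity, so $X\in O_G$.

The identifications of \S\ref{sec:surgery} make the geodesic flow $\varphi$ of $X$ an element of $\F$. Any finite geodesic segment in $X$ lies in the part that $X$ shares with $M_n$ for all large $n$. Hence $\varphi^{(n)}\to\varphi$.

For $n>i$, \eqref{eq:cauchy} gives
$$
\mu(h_nE_i\triangle h_{n-1}E_i)\le2w_n,\qquad \mu(h_n^{-1}E_i\triangle h_{n-1}^{-1}E_i)\le2w_n .
$$
Since $\sum w_n<\infty$, the sequence $h_n$ converges to some $h\in\G$, and $\psi^{(n)}\to h^{-1}\psi h$. By \eqref{eq:induction} the two limits coincide, that is, $\varphi=h^{-1}\psi h$.
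\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A geodesic flow is reversed by $v\mapsto-v$. A complete negatively curved surface has only countably many closed geodesics, so its geodesic flow is aperiodic.

Conversely, let $\psi$ be aperiodic and reversible. Apply Theorem \ref{thm:precise} with $\kappa=1/2$ to the flow $t\mapsto\psi_{t/\sqrt2}$, and divide all lengths by $\sqrt2$. The new surface has $K\le-1$, and its geodesic flow is isomorphic to $\psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
An irrational linear flow on the torus is aperiodic and is reversed by $x\mapsto-x$. This gives (2). For (1), take its product with the identity flow on $[0,1]$. For (3), take the disjoint union of the given flow and its time reversal, with the involution that exchanges the two copies.
\end{proof}

\section{Flat Loch-Ness monster surfaces}\label{sec:flat}

Two tori glued crosswise along a slit give the classical examples of minimal non-ergodic directions, which go back to Veech \cite{Veech}. With finitely many slits these directions form a null set, by \cite{KMS}. We use Theorem \ref{thm:shadow} to choose infinitely many slits so that almost all directions are non-ergodic.

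\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\mathbb T=\R^2/\Z^2$. In this proof $Z=\mathbb T\times[0,\pi)$, the measure $\mu$ is normalized Lebesgue measure, and $\varphi_t(x,\theta)=(x+te^{i\theta},\theta)$. Flux is defined as before. Choose disjoint round disks $V_n\subset\mathbb T\setminus\{p\}$ that converge to a point $p$, and a segment $I_n$ inside each $V_n$. Almost every orbit crosses $I_n$ in both time directions. Choose $L_n\ge1$ so that the points whose backward orbit of length $L_n$ misses $I_n$ have measure less than $2^{-n}$.

We construct non-empty finite collections $S_n$ of disjoint slits in $V_n$, and functions $f_n:Z\to\Z/2\Z$ that are piecewise constant along almost every orbit. A \emph{defect} of $f_n$ is a point at which exactly one of two things happens: $f_n$ jumps, or the orbit crosses a slit of $S_1\cup\dots\cup S_n$. We require that the defects have flux at most $\delta_n=2^{-n-1}/L_{n+1}$. Start with $f_0=0$ and no slits.

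Given $f_{n-1}$, let $f'(z)$ be $f_{n-1}(z)$ plus the number of defects that the orbit of $z$ has met since it last crossed $I_n$. Then $f'=f_{n-1}$ outside a set of measure $2^{-n}+L_n\delta_{n-1}=2^{1-n}$. All defects of $f'$ are based on $I_n$, so they determine a set $\Lambda$ of lines crossing $I_n$. Let $S_n$ be given by Theorem \ref{thm:shadow} for $\Lambda$, with one very short slit added if it is empty.

Outside $V_n$ put $f_n=f'$. For $z$ based in $V_n$, let $f_n(z)$ be $f'(z)$ plus the number of defects of $f'$ and of slits of $S_n$ that the orbit has met since it entered $V_n$. A defect of $f_n$ can occur only where an exceptional line leaves $V_n$. So the defects have flux at most $\delta_n$, provided that $\eps$ in Theorem \ref{thm:shadow} is small enough.

The areas of the disks $V_n$ are summable. By the Borel--Cantelli lemma, $f_n$ converges almost everywhere to a function $f$. Let $c(z,t)\in\Z/2\Z$ count the crossings of the segment $\varphi_{[0,t]}z$ with all the slits. Almost every such segment avoids $p$, and so meets only finitely many disks. The set of $z$ for which it contains a defect of $f_n$ has measure at most $t\delta_n$. Letting $n\to\infty$, we obtain for every $t>0$
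\begin{equation}\label{eq:coboundary}
f(\varphi_tz)-f(z)=c(z,t)\qquad\text{for almost every }z .
\end{equation}

Let $X$ consist of two copies of $\mathbb T\setminus\{p\}$, glued crosswise along all the slits. It is a connected double cover, branched over the endpoints of the slits. The branch points accumulate at $p$, so $X$ has infinite genus and one end. It is parabolic, being a finite branched cover of a parabolic surface. The standard holomorphic $1$-form of $\mathbb T$ lifts to a holomorphic $1$-form of area $2$.

Label the two sheets by $j\in\Z/2\Z$. The flow on $X$ in direction $\theta$ is
$$
(x,j)\mapsto\bigl(x+te^{i\theta},\ j+c((x,\theta),t)\bigr).
$$
By \eqref{eq:coboundary} and Fubini's theorem, for almost every $\theta$ the set $\{(x,j):j=f(x,\theta)\}$ is invariant, up to null sets, under all rational times. By continuity in measure it is invariant under all times. This set has half the area of $X$, so the flows in the directions $\theta$ and $\theta+\pi$ are not ergodic.
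\end{proof}

\end{document}
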